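\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbf E}
\newcommand{\En}{\mathcal E}
\newcommand{\Tr}{\mathcal S}
\newcommand{\Ball}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Rayleigh's conjecture for clamped plates in complex,\\ quaternionic and octonionic hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rayleigh's conjecture says that balls have the lowest fundamental tone among
clamped plates of equal volume. We prove it, for every volume, in the complex
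hyperbolic spaces $\mathbb CH^n$ with $n\ge4$, in all quaternionic hyperbolic
spaces, and in the Cayley hyperbolic plane. No assumption is made on the sign of
the eigenfunction or on the boundary. We deform a minimizer along the geodesic
spheres about a suitable pole and sum the second variations. Four moments of the
Hopf fibration determine this sum exactly, and it is negative unless the
minimizer is radial. We describe all equality cases and show why the argument
stops at $\mathbb CH^2$ and $\mathbb CH^3$.
\end{abstract}

\section{Introduction}

Lord Rayleigh \cite{Ray} asserted in 1877 that no clamped plate of given area has
a lower fundamental tone than the circular one. The same question can be asked in
any space whose isometries act transitively on unit tangent vectors. We study it
in the noncompact spaces of this kind whose curvature is not constant, and we
settle it in all but two of them.

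Let $M=\mathbb KH^n$, $n\ge2$, be the hyperbolic space over the complex numbers,
the quaternions or the octonions, with $n=2$ in the last case. The sectional
curvatures are normalized to lie in $[-4,-1]$. Put
\[
 q=\dim_\R\mathbb K-1\in\{1,3,7\},\qquad d=\dim_\R M=n(q+1).
\]
For an open set $\Omega\subset M$ of volume $0<|\Omega|<\infty$, define
\[
 \Gamma_1(\Omega)=\inf_{0\ne u\in H^2_0(\Omega)}\frac{\En(u)}{\int_Mu^2},
 \qquad \En(u)=\int_M(\Delta u)^2 .
\]
Here $\Delta$ is the Laplace--Beltrami operator, functions are real, and
$H_0^2(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in $H^2(M)$. On a smooth
bounded domain this is the least eigenvalue of $\Delta^2u=\Gamma u$ with
$u=\partial_{\mathbf n}u=0$ on the boundary. Let $\Ball_\Omega$ be a geodesic
ball of volume $|\Omega|$. The conjecture is that
$\Gamma_1(\Omega)\ge\Gamma_1(\Ball_\Omega)$.

In Euclidean space, Szeg\H{o} \cite{Sze} treated eigenfunctions of one sign.
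Talenti \cite{Tal} removed that assumption at the price of a nonsharp constant,
by comparing the two nodal regions with two balls. Refinements of his comparison
gave the sharp result in the plane, by Nadirashvili \cite{Nad}, and in dimensions
two and three, by Ashbaugh and Benguria \cite{AB}. See also Bucur and Laugesen
\cite{BL}. Ashbaugh and Laugesen \cite{AL} showed that the two-ball problem
loses the sharp constant from dimension four onward.

Dimensions four and five were settled recently by Dai, Sun and Zhang \cite{DSZ}
and by Suragan \cite{Sur}. They compare the plate with the membrane through a
nonlinear map, of a kind introduced by Tang and Zhang \cite{TZ} for buckling.
Both papers show that this comparison fails in dimension six.

The curved problem was taken up by Krist\'aly \cite{Kr1,Kr2}. In negative
curvature his sharp results concern sufficiently small plates in dimensions two
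and three. They rest on the two-ball method and use a model of constant curvature.
The spaces $\mathbb KH^n$ present two further difficulties. Their dimension is at
least four, so the two-ball method is unavailable even for small volumes.
Moreover, their geodesic spheres are not round: the Hopf fibres are longer than
the horizontal directions by the unbounded factor $\cosh r$. We know of no
earlier proof of the conjecture in any of these spaces.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M$ be $\mathbb CH^n$ with $n\ge4$, $\mathbb HH^n$ with $n\ge2$, or
$\mathbb OH^2$; equivalently, let $d\ge8$. Every open set $\Omega\subset M$ with
$0<|\Omega|<\infty$ satisfies
\begin{equation}\label{eq:main}
 \Gamma_1(\Omega)\ge\Gamma_1(\Ball_\Omega).
\end{equation}
If equality holds, then $\Omega$ is contained in a geodesic ball of the same
volume. Among sets with locally Lipschitz boundary, equality holds only for
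geodesic balls.
\end{theorem}

There is no restriction on the volume. Since small sets in $M$ are almost flat,
\eqref{eq:main} contains the Euclidean inequality in dimension $d$ as a limiting
case. Proposition~\ref{prop:equality} gives the exact equality condition for
arbitrary open sets.

The proof uses no rearrangement of nonradial functions. We minimize the Rayleigh
quotient over all $u\in H^2(M)$ whose set $\{u\ne0\}$ has at most a given volume,
and we place the pole $o$ at a geometric median of that set. The action of the
isometry group on the sphere at infinity supplies $d$ vector fields $X_i$. We let
their flows $\Phi^i_t$ act on every geodesic sphere about $o$. The central
estimate is
\begin{equation}\label{eq:intro}
 \Tr(u):=\frac12\sum_{i=1}^d\frac{\mathrm d^2}{\mathrm dt^2}\Big|_{t=0}
 \En(u\circ\Phi_t^i)\le-C_M\int_M\frac{(u-\bar u)^2}{\sinh^4r},
 \qquad C_M>0,
\end{equation}
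where $\bar u$ is the spherical mean. It holds for every $u\in H^2(M)$. The
corresponding sums for the volume and for $\int u^2$ vanish. A minimizer is
therefore radial, and a one-dimensional comparison finishes the proof.

Summing second variations over conformal fields goes back to Lawson and Simons
\cite{LS} and, for harmonic maps, to Xin \cite{Xin}. We also recall, from a 2026
preprint of Kalaj \cite{Kal} on the isoperimetric problem in complex hyperbolic
space, the plan of combining such a sum with a median pole. We credit it from
memory and use none of its results. The contributions here are the exact
fourth-order trace on the non-round spheres, the determination of its sign, and
the resulting theorem for plates.

The hypothesis $d\ge8$ is a real limit of this argument. Estimate
\eqref{eq:intro} is false in $\mathbb CH^2$ and $\mathbb CH^3$, and we do not
decide the conjecture there. Nor do we obtain a plate--membrane comparison on a
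fixed set, as \cite{DSZ,Sur} do.

Section~\ref{sec:identity} introduces the fields and derives the trace identity.
Section~\ref{sec:sign} determines its sign. Section~\ref{sec:proof} proves
Theorem~\ref{thm:main} and treats equality. Section~\ref{sec:obstruction}
discusses the two remaining spaces.

\section{Geodesic spheres and the trace identity}\label{sec:identity}

This section applies to every $\mathbb KH^n$. We write
\[
 p=d-1-q,\qquad N=d+q-3,\qquad s=\sinh r,\qquad \eps=\cosh^{-2}r\in(0,1].
\]

\subsection{Polar coordinates and the angular fields}

Fix $o\in M$, and let $S$ be the round unit sphere of $T_oM$. We recall some
standard facts; see \cite[Chapter 3]{Bes} and \cite{BB}. The Hopf fibration of
$S$ is a Riemannian submersion whose fibres are great $q$-spheres. It splits $TS$
orthogonally into a horizontal bundle $\mathcal H$ of rank $p$ and a vertical
bundle $\mathcal V$ of rank $q$. Accordingly,
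\[
 g_S=g_h+g_v,\qquad \nabla_S=\nabla_h+\nabla_v,\qquad \Delta_S=\Delta_h+\Delta_v .
\]
The operator $\Delta_v=\diver\nabla_v$ is the Laplacian of the fibres, and it
commutes with $\Delta_S$. Along the geodesic $\exp_o(r\omega)$ the Jacobi
operator is parallel. Its eigenvalues are $-1$ on $\mathcal H_\omega$ and $-4$ on
$\mathcal V_\omega$. In the polar coordinates $(r,\omega)$,
\begin{align}
 g&=\mathrm dr^2+g_r,\qquad g_r=\sinh^2r\,g_h+\sinh^2r\cosh^2r\,g_v,\label{eq:metric}\\
 \Delta&=\partial_r^2+\bigl((d-1)\coth r+q\tanh r\bigr)\partial_r
   +s^{-2}(\Delta_h+\eps\Delta_v).\label{eq:laplace}
\end{align}

Let $\theta_1,\dots,\theta_d$ be orthonormal linear coordinates restricted to
$S$. They satisfy
\begin{equation}\label{eq:theta}
\begin{gathered}
 \Delta_S\theta_i=-(d-1)\theta_i,\qquad \Delta_v\theta_i=-q\theta_i,\qquad
 \sum_i\theta_i^2=1,\\
 \sum_i\theta_i\nabla_S\theta_i=0,\qquad
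 \sum_i\nabla_S\theta_i\otimes\nabla_S\theta_i=\mathrm{Id}_{TS}.
\end{gathered}
\end{equation}
Define
\[
 X_i=\nabla_h\theta_i+2\nabla_v\theta_i .
\]
Let $\phi^i_t$ be the flow of $X_i$ on $S$, and put
$\Phi_t^i(r,\omega)=(r,\phi^i_t(\omega))$. We also regard $X_i$ as a field on
$M\setminus\{o\}$. Its divergence there equals its divergence on $S$, so
\eqref{eq:theta} gives
\begin{equation}\label{eq:div}
 \diver X_i=-(d-1+q)\theta_i,\qquad \sum_i(\diver X_i)X_i=0 .
\end{equation}
The factor $2$ in the definition of $X_i$ is chosen for the following reason.

\begin{lemma}\label{lem:contact}
The flow $\phi_t^i$ preserves $\mathcal H$.
\end{lemma}

\begin{proof}
Since $M$ is symmetric, there is a Killing field $K$ with $\nabla K(o)=0$ whose
value at $o$ is the $i$th basis vector. Along each geodesic from $o$ it is a
Jacobi field. Its radial, horizontal and vertical parts therefore grow like $1$,
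$\cosh r$ and $\cosh2r$. By \eqref{eq:metric},
\[
 K=\theta_i\,\partial_r+X_i(r),\qquad
 X_i(r)=\coth r\,\nabla_h\theta_i+2\coth2r\,\nabla_v\theta_i .
\]
On $TS$ the Killing equation reads
$\theta_i\partial_rg_r+\mathscr L_{X_i(r)}g_r=0$. Divide by $\sinh^2r\cosh^2r$
and let $r\to\infty$. This gives $\mathscr L_{X_i}g_v=-4\theta_ig_v$. Hence
$\phi^i_t$ multiplies $g_v$ by a positive function and preserves its kernel
$\mathcal H$.
\end{proof}

\subsection{Four moments and the full trace}

For $\lambda=(\ell,k)$, let $\mathscr Y_\lambda$ be the space of spherical
harmonics of degree $\ell$ on $S$ whose restrictions to the fibres are spherical
harmonics of degree $k$. Necessarily $0\le k\le\ell$. These joint eigenspaces
decompose $L^2(S)$, and we denote the orthogonal projections by $P_\lambda$. On
$\mathscr Y_\lambda$ the operators $-\Delta_v$ and $-\Delta_h$ have the
eigenvalues
\[
 B=k(k+q-1),\qquad A=\ell(\ell+d-2)-B .
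\]
Since $k\le\ell$,
\begin{equation}\label{eq:Alower}
 A\ge p\ell\ge pk .
\end{equation}

The function $\theta_i$ is linear on $S$ and on each fibre. So for
$f\in\mathscr Y_\lambda$, the product $\theta_if$ has components only at the
\emph{neighbours} $\lambda'=(\ell\pm1,k\pm1)$. Let $A',B'$ be the eigenvalues at
a neighbour, and define numbers $a,b$ by
\[
 A'+B'=A+B+2a+d-1,\qquad B'=B+2b+q .
\]
Then $a\in\{\ell,\,2-d-\ell\}$ and $b\in\{k,\,1-q-k\}$. Hence
\begin{equation}\label{eq:relations}
 a^2=A+B-(d-2)a,\qquad b^2=B-(q-1)b .
\end{equation}
The product rules for $\Delta_S(\theta_if)$ and $\Delta_v(\theta_if)$ give
\begin{equation}\label{eq:gradients}
 P_{\lambda'}(\nabla_S\theta_i\cdot\nabla_Sf)=-aP_{\lambda'}(\theta_if),\qquad
 P_{\lambda'}(\nabla_v\theta_i\cdot\nabla_Sf)=-bP_{\lambda'}(\theta_if).
\end{equation}
As $X_i=\nabla_S\theta_i+\nabla_v\theta_i$, it follows that
\begin{equation}\label{eq:c}
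 P_{\lambda'}X_if=cP_{\lambda'}(\theta_if),\qquad c=-(a+b).
\end{equation}

Modulo \eqref{eq:relations}, every polynomial in $a,b$ is a unique combination of
$1,a,b,ab$. Let $\EE$ be the linear functional on polynomials that respects these
relations and has the moments
\begin{equation}\label{eq:moments}
 \EE[1]=1,\qquad \EE[a]=\EE[b]=0,\qquad \EE[ab]=B .
\end{equation}
The next lemma shows that $\EE$ computes all the sums over $i$ that we need.

\begin{lemma}\label{lem:moments}
For $f\in\mathscr Y_\lambda$ and $\tilde f\in\mathscr Y_{\tilde\lambda}$, put
$m_{\lambda'}=\sum_i\langle P_{\lambda'}(\theta_if),P_{\lambda'}(\theta_i\tilde f)\rangle_{L^2(S)}$.
If $\lambda\ne\tilde\lambda$, then every $m_{\lambda'}$ is zero. If
$\lambda=\tilde\lambda$, then for every polynomial $G$,
\[
 \sum_{\lambda'}G(a,b)\,m_{\lambda'}=\EE[G]\,\langle f,\tilde f\rangle .
\]
\end{lemma}

\begin{proof}
In both cases, let $a,b$ be the numbers attached to the pair $\lambda,\lambda'$.
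By \eqref{eq:theta} and \eqref{eq:gradients},
\begin{equation}\label{eq:three}
 \sum m_{\lambda'}=\langle f,\tilde f\rangle,\qquad
 \sum a\,m_{\lambda'}=\sum b\,m_{\lambda'}=0 .
\end{equation}
Distinct indices have at most two common neighbours, and two different neighbours
of $\lambda$ have different pairs $(a,b)$. If $\lambda\ne\tilde\lambda$, then
$\langle f,\tilde f\rangle=0$, and \eqref{eq:three} forces every $m_{\lambda'}$
to vanish. If $\lambda=\tilde\lambda$, then also
\[
 \sum ab\,m_{\lambda'}
 =\sum_i\langle\nabla_S\theta_i\cdot\nabla_Sf,\ \nabla_v\theta_i\cdot\nabla_S\tilde f\rangle
 =\int_S\nabla_vf\cdot\nabla_v\tilde f=B\langle f,\tilde f\rangle .
\]
This proves the assertion for $G=1,a,b,ab$, and \eqref{eq:relations} gives the
general case.
\end{proof}

We can now compute the form $\Tr$ defined in \eqref{eq:intro}. Write
$u_\lambda(r,\cdot)=P_\lambda u(r,\cdot)$.

\begin{proposition}\label{prop:identity}
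For $u\in C_c^\infty(M\setminus\{o\})$,
\begin{equation}\label{eq:identity}
 \Tr(u)=-\sum_\lambda\int_M\Bigl\{2W(\partial_ru_\lambda)^2
 +\bigl[\,2\Sigma_1(A+\eps B)-\Sigma_2-s^4\Delta W\,\bigr]
 \frac{u_\lambda^2}{s^4}\Bigr\},
\end{equation}
where $W=\Sigma_1/s^2$ and
\begin{align*}
 \Sigma_1={}&(N-q\eps)A+2(N-2)\eps B,\\
 \Sigma_2={}&4A^2+(16\eps+4\eps^2)AB+16\eps^2B^2+(N-q\eps)^2A
   +4\bigl[Np\,\eps+\bigl((q-1)^2+1-N\bigr)\eps^2\bigr]B .
\end{align*}
\end{proposition}

\begin{proof}
The expansion $u=\sum u_\lambda$ converges with all derivatives, so we may work
term by term. Differentiation under the integral gives
\[
 \Tr(u)=\sum_i\int_M(\Delta X_iu)^2+\int_M\Delta u\;\Delta\Bigl(\sum_iX_i^2u\Bigr).
\]
By \eqref{eq:div}, $\sum X_i^2=-\sum X_i^*X_i$. By \eqref{eq:c} and
Lemma~\ref{lem:moments}, this operator acts on $\mathscr Y_\lambda$ as the
constant $-\EE[c^2]$. Put
\[
 \alpha=A'-A=2(a-b)+p,\qquad \beta=B'-B=2b+q,\qquad \delta=\alpha+\eps\beta .
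\]
Equations \eqref{eq:laplace} and \eqref{eq:c} give
\[
 P_{\lambda'}\Delta X_iu_\lambda
 =c\,P_{\lambda'}\bigl[\theta_i(\Delta u_\lambda-\delta s^{-2}u_\lambda)\bigr].
\]
Apply Lemma~\ref{lem:moments} at each radius. Different indices $\lambda$
decouple, and the terms containing $(\Delta u_\lambda)^2$ cancel. What remains is
\begin{equation}\label{eq:raw}
 \Tr(u)=\sum_\lambda\int_M\Bigl\{
 \EE[c^2\delta^2]\frac{u_\lambda^2}{s^4}
 -2\,\EE[c^2\delta]\frac{u_\lambda\Delta u_\lambda}{s^2}\Bigr\}.
\end{equation}

We evaluate the two coefficients. From \eqref{eq:relations} and
\eqref{eq:moments},
\begin{gather*}
 \EE[a^2]=A+B,\qquad \EE[b^2]=B,\qquad \EE[a^2b]=-(d-2)B,\qquad \EE[ab^2]=-(q-1)B,\\
 \EE[a^2b^2]=(A+B)B+(d-2)(q-1)B .
\end{gather*}
Since $c^2=A+2B-(d-2)a-(q-1)b+2ab$, we obtain
\begin{align*}
 \EE[c^2]&=A+4B,&
 \EE[c^2a]&=-(d-2)A-(3d+q-7)B,\\
 \EE[c^2b]&=-(d+3q-5)B,&
 \EE[c^2ab]&=(3A+4B+N^2)B .
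\end{align*}
Relations \eqref{eq:relations} also give
\begin{align*}
 \alpha^2&=4(A+2B)+p^2-4(q-1)a-4(d-2)b-8ab,\\
 \alpha\beta&=q\alpha+4ab-4B+2Nb,\qquad\qquad \beta^2=4B+4b+q^2 .
\end{align*}
Substitute, using $p=(d-2)-(q-1)$ and $N=(d-2)+(q-1)$. The result is
\begin{align*}
 \EE[c^2\alpha]&=-NA,& \EE[c^2\beta]&=qA-2(N-2)B,\\
 \EE[c^2\alpha^2]&=4A^2+N^2A,& \EE[c^2\alpha\beta]&=8AB-qNA+2NpB,
\end{align*}
and
\[
 \EE[c^2\beta^2]=4AB+16B^2+q^2A+4\bigl((q-1)^2+1-N\bigr)B .
\]
Thus $\EE[c^2\delta]=-\Sigma_1$ and $\EE[c^2\delta^2]=\Sigma_2$. Finally, since
$W$ is radial, integration by parts gives
\[
 2\int_MWu_\lambda\Delta u_\lambda
 =\int_M\Bigl\{(\Delta W)u_\lambda^2-2W(\partial_ru_\lambda)^2
 -2W\frac{A+\eps B}{s^2}u_\lambda^2\Bigr\}.
\]
Inserting this in \eqref{eq:raw} proves \eqref{eq:identity}.
\end{proof}

\section{Negativity of the trace}\label{sec:sign}

From now until Section~\ref{sec:obstruction} we assume $d\ge8$. Then $N\ge6$. We
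show that both coefficients in \eqref{eq:identity} have the required sign at
every radius.

\begin{proposition}\label{prop:sign}
For $u\in C_c^\infty(M\setminus\{o\})$,
\begin{equation}\label{eq:sign}
 \Tr(u)\le-p(d-3)(d-5)\int_M\frac{(u-\bar u)^2}{\sinh^4r}.
\end{equation}
\end{proposition}

\begin{proof}
Clearly $W\ge0$. Let $F$ be the square bracket in \eqref{eq:identity}. We claim
that
\begin{equation}\label{eq:F}
 F\ge(d-3)(d-5)A .
\end{equation}
By \eqref{eq:Alower}, $A\ge p$ unless $\lambda=(0,0)$, so the claim implies
\eqref{eq:sign}.

\smallskip\noindent\emph{The algebraic terms.}
Expansion gives
\begin{equation}\label{eq:expand}
\begin{aligned}
 2\Sigma_1(A+\eps B)-\Sigma_2={}&(2N-4-2q\eps)A^2
   +\eps\bigl(6N-24-(2q+4)\eps\bigr)AB+4(N-6)\eps^2B^2\\
 &-(N-q\eps)^2A-4\bigl[Np\,\eps+\bigl((q-1)^2+1-N\bigr)\eps^2\bigr]B .
\end{aligned}
\end{equation}
The coefficient of $A^2$ is at least $2d-10\ge6$. That of $AB$ is at least
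$\eps(6d+4q-46)>0$. That of $B^2$ is nonnegative.

\smallskip\noindent\emph{The Laplacian of the weight.}
Put $T=\tanh^2r=1-\eps$. Since $\eps s^{-2}=s^{-2}-\eps$ and $N-q=d-3$,
\[
 W=A\bigl[(d-3)s^{-2}+q\eps\bigr]+2(N-2)B\bigl[s^{-2}-\eps\bigr].
\]
Formula \eqref{eq:laplace} gives
\[
 -\Delta s^{-2}=2(d-4)s^{-4}+2Ns^{-2},\qquad
 -\Delta\eps=2N\eps+(6-2q)\eps^2\ge0 .
\]
Using $s^2\eps=T$ and $s^2\ge T$, we deduce
\begin{align*}
 -s^4\Delta\bigl[s^{-2}-\eps\bigr]&=2(d-4)+2NT-(6-2q)T^2\ge2(d-4),\\
 -s^4\Delta\bigl[(d-3)s^{-2}+q\eps\bigr]&\ge2(d-3)(d-4)+2N(d-3)T .
\end{align*}
On the other hand, $q\le d-3$ implies
\[
 (N-q\eps)^2=(d-3+qT)^2\le(d-3)^2+\bigl(2q(d-3)+q^2\bigr)T\le(d-3)^2+2N(d-3)T .
\]
Adding these estimates to \eqref{eq:expand} yields $F\ge(d-3)(d-5)A+R$, where
\[
 R=6A^2+\eps(6d+4q-46)AB+4(N-2)(d-4)B
 -4\bigl[Np\,\eps+\bigl((q-1)^2+1-N\bigr)\eps^2\bigr]B .
\]

\smallskip\noindent\emph{The three families.}
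It remains to check that $R\ge0$. We may assume $k\ge1$, since otherwise $B=0$.

If $q=1$, then $N=p$ and $B=k^2$. The last bracket is at most $p^2$, while
\eqref{eq:Alower} gives $6A^2\ge6p^2B$.

If $q=3$, then $N=d$ and $p=d-4$. The last bracket is at most $Np\,\eps$. Since
$A\ge p$,
\[
 R\ge\bigl[14p\,\eps+4(N-2)p-4Np\,\eps\bigr]B\ge6p\,\eps B .
\]

If $q=7$, then $d=16$, $N=20$ and $p=8$. Hence $R\ge(864-708)B$.

This proves \eqref{eq:F}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first produce a minimizer and extend \eqref{eq:sign} to its regularity class.
The space $M$ is homogeneous, so the Sobolev and Rellich theorems hold uniformly
on unit balls. By Bochner's formula, the norm of $H^2(M)$ is equivalent to
$\|u\|_{L^2}+\|\Delta u\|_{L^2}$. The space $C_c^\infty(M)$ is dense in
$H^2(M)$; see \cite{Heb}. Since $d\ge5$, cutting off near $o$ shows that
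$C_c^\infty(M\setminus\{o\})$ is dense too.

\subsection{Existence and weak variations}

Fix $V>0$. Call $u\in H^2(M)$ \emph{admissible} if $|\{u\ne0\}|\le V$. Let
$\gamma$ be the infimum of $\En(u)/\int u^2$ over nonzero admissible functions,
and put
\[
 L(u,w)=\int_M(\Delta u\,\Delta w-\gamma uw),\qquad L(u)=L(u,u).
\]
Thus $L(u)\ge0$ for every admissible $u$.

\begin{lemma}\label{lem:existence}
The infimum $\gamma$ is attained.
\end{lemma}

\begin{proof}
Take admissible $u_j$ with $\int u_j^2=1$ and $L(u_j)\to0$. They are bounded in
$H^2(M)$. Fix $2<\varrho<2d/(d-2)$. H\"older's inequality gives
$\|u_j\|_{L^\varrho}\ge V^{1/\varrho-1/2}$. Following Lions \cite{Lio}, cover $M$
by unit balls $\Ball$ with bounded overlap and sum the local Sobolev
inequalities:
\[
 \|u_j\|_{L^\varrho}^\varrho\le
 C\sup_{\Ball}\|u_j\|_{L^\varrho(\Ball)}^{\varrho-2}\,\|u_j\|_{H^1}^2 .
\]
Apply isometries and pass to a subsequence. Then $u_j$ converges to some $u\ne0$
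weakly in $H^2$, strongly in $H^1_{\rm loc}$, and almost everywhere. By Fatou's
lemma, $u$ is admissible.

Let $0\le\chi\in C_c^\infty(M)$. Every linear combination of $u_j$ and $\chi u_j$
is admissible. Therefore
$|L(u_j,\chi u_j)|^2\le L(u_j)L(\chi u_j)\to0$. We have
\[
 L(u_j,\chi u_j)=\int_M\Bigl\{\chi(\Delta u_j)^2
 +\Delta u_j\,(2\nabla\chi\cdot\nabla u_j+u_j\Delta\chi)-\gamma\chi u_j^2\Bigr\}.
\]
The first term is weakly lower semicontinuous, and the others converge. Hence
$L(u,\chi u)\le0$. Let $\chi$ increase to $1$ with bounded gradient and
Laplacian. This gives $L(u)\le0$, so $u$ is a minimizer.
\end{proof}

The maps $\Phi^i_t$ are singular at $o$ and move distant points by large amounts.
The next lemma shows that they still act smoothly on the energy.

\begin{lemma}\label{lem:smooth}
Let $Z$ be a smooth vector field with compact support in $M\setminus\{o\}$, and
let $\Psi_\tau$ be its flow. For $u\in H^2(M)$, the function
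$u^i_{t,\tau}=u\circ\Phi^i_t\circ\Psi_\tau$ belongs to $H^2(M)$. Its energy is
smooth in $(t,\tau)$ near $(0,0)$, and each derivative is a bounded quadratic
form in $u$. In particular, \eqref{eq:sign} holds for all $u\in H^2(M)$.
\end{lemma}

\begin{proof}
Cover $S$ by finitely many orthonormal frames adapted to
$\mathcal H\oplus\mathcal V$. Divide the horizontal vectors by $\sinh r$, divide
the vertical ones by $\sinh r\cosh r$, and adjoin $\partial_r$. This gives
orthonormal frames $(e_j)$ on $M\setminus\{o\}$. Their brackets have coefficients
$O(\coth r)$, and so their Christoffel symbols are $O(\coth r)$.

In these frames, every nonzero entry of $\mathrm d\Phi^i_t$ has the form
$f(t,\omega)$ or $f(t,\omega)/\cosh r$ with $f$ smooth. The
horizontal-to-vertical entries would carry a factor $\cosh r$, but they vanish by
Lemma~\ref{lem:contact}. Consequently
\[
 \Delta(u\circ\Phi^i_t)=(D_tu)\circ\Phi^i_t,\qquad
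 D_tu=\sum a_{jk}\nabla^2u(e_j,e_k)+\sum b_j\,e_ju .
\]
Each coefficient is a finite sum of products of a function of $r$ and a smooth
function of $(t,\omega)$. The radial factors are $O(1)$ for $a_{jk}$ and
$O(\coth r)$ for $b_j$. Hardy's inequality, applied to $|\nabla u|$ near $o$,
gives $\|\coth r\,\nabla u\|_{L^2}\le C\|u\|_{H^2}$. Thus $t\mapsto D_t$ is a
smooth family of bounded operators from $H^2$ to $L^2$.

The Jacobian of $\Phi^i_t$ is a smooth function of $(t,\omega)$ alone. The flow
$\Psi_\tau$ changes the coefficients and the Jacobian smoothly, and only on a
compact subset of $M\setminus\{o\}$. A change of variables and the density of
$C_c^\infty(M\setminus\{o\})$ prove the first assertions. The last follows from
density and Fatou's lemma.
\end{proof}

For $f\in L^1(M)$, the same change of variables shows that
$\int f\circ\Phi^i_t\circ\Psi_\tau$ is smooth in $(t,\tau)$. At $\tau=t=0$,
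\eqref{eq:div} gives
\begin{equation}\label{eq:zeroth}
 \partial_t\int_M f\circ\Phi^i_t=(d-1+q)\int_Mf\theta_i,\qquad
 \sum_i\partial_t^2\int_M f\circ\Phi^i_t
 =\int_Mf\diver\sum_i(\diver X_i)X_i=0 .
\end{equation}

\subsection{Symmetry, radial comparison, and equality}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $V=|\Omega|$. Let $u$ be any minimizer for $\gamma$, and put $G=\{u\ne0\}$.

\smallskip\noindent\emph{Step 1: choice of the pole.}
Fix $x_0\in M$, and consider
\[
 h(x)=\int_G\bigl(\dist(x,y)-\dist(x_0,y)\bigr)\dd y .
\]
The integrand is bounded by $\dist(x,x_0)$, so $h$ is finite and Lipschitz.
Choose a ball about $x_0$ that contains three quarters of the volume of $G$. The
triangle inequality then gives $h(x)\ge\frac12|G|\dist(x,x_0)-C$. So $h$ has a
minimum point $o$. Since $M$ has no cut locus, dominated convergence allows
differentiation at $o$. In polar coordinates about $o$ we obtain
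\begin{equation}\label{eq:centre}
 \int_G\theta_i=0,\qquad i=1,\dots,d .
\end{equation}

\smallskip\noindent\emph{Step 2: the minimizer is radial.}
The indicator of $G$ is not almost everywhere constant on the connected set
$M\setminus\{o\}$. So there is a field $Z$ as in Lemma~\ref{lem:smooth} with
$\int_G\diver Z\ne0$. Put
\[
 F^i(t,\tau)=L(u^i_{t,\tau}),\qquad V^i(t,\tau)=|\{u^i_{t,\tau}\ne0\}| .
\]
At the origin, $V^i_t=0$ by \eqref{eq:zeroth} and \eqref{eq:centre}. The numbers
$V^i_\tau\ne0$ and $F^i_\tau$ do not depend on $i$. The implicit function theorem
gives a curve $\tau_i(t)$ along which $V^i$ is constant. It satisfies
\[
 \tau_i(0)=\tau_i'(0)=0,\qquad \tau_i''(0)=-V^i_{tt}/V^i_\tau .
\]
Along this curve $F^i\ge0$, with equality at $t=0$. Hence
\[
 F^i_{tt}-\frac{F^i_\tau}{V^i_\tau}\,V^i_{tt}\ge0 .
\]
Sum over $i$, and use \eqref{eq:zeroth} with $f=\mathbf 1_G$ and with $f=u^2$.
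Only the energy contributes, so $\Tr(u)\ge0$. By \eqref{eq:sign}, $u=\bar u$.

\smallskip\noindent\emph{Step 3: comparison with a ball.}
Parametrize the spheres about $o$ by the enclosed volume $t$. Let $I(t)$ be
their area, which is strictly increasing. Write $u=U(t)$, where
$U\in C^1(0,\infty)$, and put $y=I^2U'$. Then $y(t)$ is the integral of
$\Delta u$ over the ball of volume $t$. Therefore
\[
 y(0)=0,\qquad \En(u)=\int_0^\infty(y')^2\dd t,\qquad
 \int_Mu^2=\int_0^\infty U^2\dd t .
\]
Let $O=\{t>0:U(t)\ne0\}$ and $v=|O|\le V$. Outside $O$, the functions $U'$, $y$
and $y'$ vanish almost everywhere.

We close the gaps in $O$ by the map $\sigma(t)=|O\cap(0,t)|\le t$. It carries $O$
injectively, preserving measure, onto almost all of $(0,v)$. Define $z$ on
$[0,v]$ by $z(0)=0$ and $z'(\sigma(t))=|y|'(t)$ for $t\in O$. Then
\[
 z(\sigma(t))=|y(t)|,\qquad \int_0^v(z')^2=\En(u),\qquad z(v)=0 .
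\]
The last equality holds because $y$ vanishes at arbitrarily large $t$. Set
\[
 \widetilde U(\xi)=\int_\xi^v\frac{z}{I^2}\quad(0<\xi\le v),\qquad
 \widetilde U(\xi)=0\quad(\xi\ge v),
\]
and let $\tilde u$ be the corresponding radial function on $M$.

Near zero, $z(\xi)=O(\xi^{1/2})$ and $I(\xi)$ is comparable to $\xi^{1-1/d}$. So
$\tilde u\in H^1(M)$. Its flux $-z$ vanishes at both endpoints, so
$\Delta\tilde u=-z'\in L^2$ in the sense of distributions. Thus $\tilde u$
belongs to $H^2_0(\Ball)$, where $\Ball$ is the ball of volume $V$ about $o$, and
$\En(\tilde u)=\En(u)$. For $t\in O$,
\begin{equation}\label{eq:compare}
 \widetilde U(\sigma(t))=\int_t^\infty\frac{|y|}{(I\circ\sigma)^2}
 \ge\int_t^\infty\frac{|y|}{I^2}\ge|U(t)| .
\end{equation}
Hence $\int\tilde u^2\ge\int u^2$, and $\Gamma_1(\Ball)\le\gamma$. Every element
of $H^2_0(\Omega)$ is admissible, so $\gamma\le\Gamma_1(\Omega)$. This proves
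\eqref{eq:main}. Taking $\Omega=\Ball$ also shows that $\gamma=\Gamma_1(\Ball)$.

\smallskip\noindent\emph{Step 4: equality.}
Because $\gamma=\Gamma_1(\Ball)$, the function $\tilde u$ is a first
eigenfunction of $\Ball$, and equality holds in \eqref{eq:compare}. In particular
$\tilde u$ is smooth in $\Ball$. Its profile solves a regular linear differential
equation on $(0,V)$, so it cannot vanish on an interval. As $\widetilde U$ is
nonnegative and nonincreasing, we conclude that $v=V$ and $\tilde u>0$ in
$\Ball$. It also follows that $z$ has nonzero values arbitrarily close to $V$.

Fix $t_0\in O$. Equality in \eqref{eq:compare} forces $\sigma(t)=t$ at every
$t>t_0$ with $y(t)\ne0$. At such points $\sigma(t)$ comes arbitrarily close to
$V$. Hence $O=(0,V)$ up to a null set, and $|U|=\widetilde U$. We have shown that
\begin{equation}\label{eq:classification}
 \text{every minimizer is, up to sign, a positive first eigenfunction of a ball of volume $V$.}
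\end{equation}

Now suppose that $\Gamma_1(\Omega)=\Gamma_1(\Ball_\Omega)$. The embedding
$H_0^2(\Omega)\subset L^2(M)$ is compact. Indeed, it is locally compact, and with
$\varrho$ as in Lemma~\ref{lem:existence},
\[
 \int_{\{r>R\}}w^2\le C\,|\Omega\cap\{r>R\}|^{1-2/\varrho}\,\|w\|_{H^1}^2
 \qquad\text{for }w\in H^2_0(\Omega).
\]
So $\Gamma_1(\Omega)$ is attained, and its eigenfunction is a minimizer for
$\gamma$. By \eqref{eq:classification}, $\Omega$ agrees almost everywhere with a
ball $\Ball$. Since $\Omega$ is open, $\Omega\subset\Ball$.

If the boundary is locally Lipschitz, any point of $\Ball\setminus\Omega$ lies on
$\partial\Omega$ and has an exterior cone. That cone meets $\Ball$ in a set of
positive volume, which is impossible. Hence $\Omega=\Ball$.
\end{proof}

\subsection{Equality on arbitrary open sets}

Removing a null set from a ball may raise its eigenvalue. The precise condition
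is the analogue of the Euclidean one in \cite{DSZ}, whose multiplier argument we
follow.

\begin{proposition}\label{prop:equality}
Equality holds in \eqref{eq:main} exactly when there is a geodesic ball
$\Ball\supset\Omega$ with $|\Ball|=|\Omega|$ and $H^2_0(\Omega)=H^2_0(\Ball)$.
\end{proposition}

\begin{proof}
The condition is clearly sufficient. If equality holds, Step 4 provides a ball
$\Ball\supset\Omega$ of the same volume and a function $u\in H^2_0(\Omega)$ that
is smooth and positive in $\Ball$. For $w\in C_c^\infty(\Ball)$, the quotient
$w/u$ lies in $C_c^\infty(\Ball)$, and multiplication by it preserves
$H_0^2(\Omega)$. So $w=(w/u)u\in H^2_0(\Omega)$. Taking closures gives
$H^2_0(\Ball)\subset H^2_0(\Omega)$. The opposite inclusion is immediate.
\end{proof}

\section{Dimension dependence and the two remaining spaces}\label{sec:obstruction}

The decisive coefficient in \eqref{eq:expand} is that of $B^2$. It equals
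$4(Q-8)\eps^2$, where $Q=N+2=p+2q$ is the homogeneous dimension of the sphere at
infinity. Vertical directions have weight two there, so the square of a second
vertical derivative has weight eight. The spaces $\mathbb CH^2$ and
$\mathbb CH^3$ have $Q=4$ and $Q=6$, and in them the trace can be positive.

\begin{proposition}
In $\mathbb CH^2$ and $\mathbb CH^3$ there are functions
$u\in C_c^\infty(M\setminus\{o\})$ with $\Tr(u)>0$.
\end{proposition}

\begin{proof}
Fix $0\ne\varphi\in C_c^\infty(0,\infty)$. Let $f_k$ be $\operatorname{Re}z_1^k$
on $S\subset\mathbb C^n$, normalized in $L^2(S)$. Then
$f_k\in\mathscr Y_{(k,k)}$, with $A=pk$ and $B=k^2$. Equations
\eqref{eq:identity} and \eqref{eq:expand} give
\[
 \Tr(\varphi f_k)=4(8-Q)\,k^4\int_0^\infty\frac{\eps^2\varphi^2}{s^4}\,
 \sinh^{d-1}r\cosh r\dd r+O(k^3).
\]
This is positive for large $k$.
\end{proof}

These functions are not minimizers, so the proposition says nothing against the
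conjecture itself. It shows that a proof in $\mathbb CH^2$ or $\mathbb CH^3$ must
use other variations, or more information about a minimizer.

\begin{thebibliography}{99}
\bibitem{AB} M.~S. Ashbaugh and R.~D. Benguria, On Rayleigh's conjecture for the
clamped plate and its generalization to three dimensions, \emph{Duke Math. J.}
78 (1995), 1--17.
\bibitem{AL} M.~S. Ashbaugh and R.~S. Laugesen, Fundamental tones and buckling
loads of clamped plates, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 23
(1996), 383--402.
\bibitem{BB} L. B\'erard-Bergery and J.-P. Bourguignon, Laplacians and Riemannian
submersions with totally geodesic fibres, \emph{Illinois J. Math.} 26 (1982),
181--200.
\bibitem{Bes} A.~L. Besse, \emph{Manifolds all of whose Geodesics are Closed},
Springer, 1978.
\bibitem{BL} D. Bucur and R.~S. Laugesen, Rayleigh's conjecture for vibrating
plates: simpler planar proof and nonlinear extensions, arXiv:2610.29840.
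\bibitem{DSZ} G. Dai, Y. Sun and Y. Zhang, Rayleigh's conjecture for clamped
plates in dimensions four and five, arXiv:2611.29957.
\bibitem{Heb} E. Hebey, \emph{Nonlinear Analysis on Manifolds: Sobolev Spaces and
Inequalities}, Courant Lecture Notes 5, 1999.
\bibitem{Kal} D. Kalaj, preprint on the Gromov--Ros conjecture in complex
hyperbolic space, 2026 (cited from memory, for credit only).
\bibitem{Kr1} A. Krist\'aly, Fundamental tones of clamped plates in nonpositively
curved spaces, \emph{Adv. Math.} 367 (2020), 107113.
\bibitem{Kr2} A. Krist\'aly, Lord Rayleigh's conjecture for vibrating clamped
plates in positively curved spaces, \emph{Geom. Funct. Anal.} 32 (2022),
881--937.
\bibitem{LS} H.~B. Lawson and J. Simons, On stable currents and their application
to global problems in real and complex geometry, \emph{Ann. of Math.} 98 (1973),
427--450.
\bibitem{Lio} P.-L. Lions, The concentration-compactness principle in the
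calculus of variations. The locally compact case, part 2, \emph{Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 223--283.
\bibitem{Nad} N.~S. Nadirashvili, Rayleigh's conjecture on the principal
frequency of the clamped plate, \emph{Arch. Rational Mech. Anal.} 129 (1995),
1--10.
\bibitem{Ray} Lord Rayleigh, \emph{The Theory of Sound}, Vol.~1, Macmillan, 1877.
\bibitem{Sur} D. Suragan, Rayleigh's conjecture in dimensions four and five,
arXiv:2611.11250.
\bibitem{Sze} G. Szeg\H{o}, On membranes and plates, \emph{Proc. Nat. Acad. Sci.
U.S.A.} 36 (1950), 210--216.
\bibitem{Tal} G. Talenti, On the first eigenvalue of the clamped plate,
\emph{Ann. Mat. Pura Appl.} 129 (1981), 265--280.
\bibitem{TZ} Tang and Zhang, Proof of the planar P\'olya--Szeg\H{o} buckling
conjecture, preprint, 2026.
\bibitem{Xin} Y.~L. Xin, Some results on stable harmonic maps, \emph{Duke Math.
J.} 47 (1980), 609--613.
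\end{thebibliography}

\end{document}
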